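\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\ee}{\mathbf e}
\newcommand{\fq}{f^{\mathbf q}}
\newcommand{\dd}{\mathsf d}
\newcommand{\ind}[1]{\mathbf 1_{[#1]}}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}
\DeclareMathOperator*{\Av}{Av}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}

\title{Localization and symmetry breaking for the discrete\\ Gaussian Free Field with disordered pinning on $\Z^d$, $d\geq2$}
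\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the discrete Gaussian Free Field on $\Z^d$, $d\geq2$, with a square-well potential whose strengths are i.i.d.\ with mean $h$ and may have either sign. The critical point $h_c$ of its free energy is known. We describe its Gibbs measures.

We prove that the field has an infinite volume limit exactly when $h>h_c$, and that the localized phase contains a second transition, at a point $h_s\in(h_c,\infty)$. For $h_c<h<h_s$ the symmetry $\varphi\mapsto-\varphi$ is spontaneously broken, and the fraction of sites on the chosen side tends to one as $h\downarrow h_c$. For $h>h_s$ there is a unique Gibbs measure with sublinear growth. For all but countably many $h>h_c$, every translation covariant state with sublinear growth is a mixture of the plus and minus states. The results hold for every intensity of the disorder. Symmetry breaking induced by disorder was conjectured by Giacomin and Lacoin for $d\ge3$.
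\end{abstract}

\section{The model}

An interface is a function $\varphi\in\R^{\Z^d}$, where $d\geq2$. Fix $a,b>0$ and $h\in\R$. The environment $\ee=(e_x)_{x\in\Z^d}$ is an i.i.d.\ family with law $\PP$. We assume that $e_0$ is centered and not constant, and that $\E\exp(te_0)<\infty$ for all $t\in\R$. This covers the $\pm1$ variables of Coquille and Mi\l o\'s \cite{CM2} as well as Gaussian disorder. Put
\[
V_x=b\,e_x+h,\qquad \delta_x=\ind{|\varphi_x|\leq a},
\]
and call $x$ a \emph{contact} if $\delta_x=1$. For a finite set $\Lambda\Subset\Z^d$ and a boundary condition $\eta$, the Gibbs measure in $\Lambda$ is carried by the interfaces equal to $\eta$ outside $\Lambda$ and is given by
\begin{equation}\label{eq:model}
\mu_\Lambda^{\ee,\eta}(d\varphi)\propto\exp\Big(-\calH_\Lambda(\varphi)+\sum_{x\in\Lambda}V_x\delta_x\Big)\prod_{x\in\Lambda}d\varphi_x,\qquad
\calH_\Lambda(\varphi)=\frac1{4d}\sum_{xy}(\varphi_x-\varphi_y)^2 .
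\end{equation}
The last sum runs over the edges which meet $\Lambda$. We write $P_\Lambda^\eta$ for the free field, obtained when $V\equiv0$. Its covariance is the Green function $G_\Lambda$ of the simple random walk killed outside $\Lambda$.

We use the sup norm on $\Z^d$ and set $\Lambda_n=\{x:|x|\le n\}$ and $\Lambda_n(x)=x+\Lambda_n$. The outer boundary of $\Lambda$ is $\partial\Lambda$, the shift by $x$ is $\tau_x$, and $\Av_{x\in B}$ stands for $|B|^{-1}\sum_{x\in B}$.

A \emph{Gibbs measure} in the environment $\ee$ is a probability measure on $\R^{\Z^d}$ whose conditional laws in finite sets are given by \eqref{eq:model}. It is \emph{tempered} if $|\varphi_x|=o(|x|)$ almost surely. A \emph{covariant state} is a measurable map which assigns a tempered Gibbs measure to almost every $\ee$ and commutes with the shifts.

The model was introduced in \cite{CM1,CM2}. There the authors ask for its phase diagram, and for the meaning of a positive or vanishing free energy in terms of the interface. Later work \cite{GL18,Lac,GL22} located the critical line and estimated the free energy near it. Here we turn to the interface itself. Does it stay at a bounded height when the free energy is positive? If so, does it fluctuate around the well, or does it choose a side? How many Gibbs measures are there?

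\section{Results}

The quenched free energy is
\[
\fq(h)=\lim_{n\to\infty}|\Lambda_n|^{-1}\log P^0_{\Lambda_n}\Big(\exp\sum_{x\in\Lambda_n}V_x\delta_x\Big).
\]
The limit exists in mean and is nonnegative and convex in $h$ \cite{CM1}. It also holds almost surely, since the variance of the $n$-th term is $O(n^{-d})$ by the Efron--Stein inequality. Giacomin and Lacoin \cite{GL18} for $d\geq3$, and Lacoin \cite{Lac} for $d=2$, proved that the quenched and annealed critical points agree:
\begin{equation}\label{eq:hc}
\fq(h)>0\quad\Longleftrightarrow\quad h>h_c:=-\log\E\exp(b\,e_0).
\end{equation}
We use no other result on the disordered model.\footnote{These two papers fix the width of the well, to $a=\sqrt{2d}$ in our units. This value plays no role in their arguments. A reader who wishes to rely only on the literal statements may take $a=\sqrt{2d}$ throughout.}

Our first theorem gives the meaning of \eqref{eq:hc} for the interface.

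\begin{theorem}\label{thm:loc}
Let $d\geq2$ and $b>0$.
\begin{enumerate}
\item If $h>h_c$, then $\PP$-a.s.\ $\mu^{\ee,0}_\Lambda$ converges weakly, as $\Lambda\uparrow\Z^d$, to a tempered Gibbs measure $\mu^\ee$. There are $c,C>0$ such that for all $t\geq2$,
\[
\sup_{\Lambda\Subset\Z^d}\E\,\mu^{\ee,0}_\Lambda(|\varphi_0|>t)\leq
\begin{cases}C\exp(-ct^2/\log t)&\text{for }d=2,\\ C\exp(-ct^2)&\text{for }d\geq3.\end{cases}
\]
\item If $h\leq h_c$, then $\PP$-a.s.\ $\mu^{\ee,0}_{\Lambda}(|\varphi_0|\leq t)\to0$ as $\Lambda\uparrow\Z^d$, for every $t$.
\end{enumerate}
\end{theorem}

The main result is that there is a second critical line inside the localized phase. Its order parameter is the limit of
\[
m_n(\varphi)=\Av_{x\in\Lambda_n}\sgn\varphi_x .
\]

\begin{theorem}\label{thm:ssb}
Let $d\geq2$ and $b>0$. For every $h>h_c$ there are $\theta(h)\in[0,1)$ and two covariant states $\mu^{\ee,+}$, $\mu^{\ee,-}$, exchanged by $\varphi\mapsto-\varphi$, such that $\PP$-a.s.
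\[
\mu^\ee=\tfrac12\big(\mu^{\ee,+}+\mu^{\ee,-}\big)\qquad\text{and}\qquad m_n\to\pm\theta(h)\quad\mu^{\ee,\pm}\text{-a.s.}
\]
The function $\theta$ is nonincreasing, and there is $h_s=h_s(b)$ with $h_c<h_s<\infty$ such that:
\begin{enumerate}
\item For $h_c<h<h_s$ we have $\theta(h)>0$, so that $\mu^{\ee,+}$ and $\mu^{\ee,-}$ are mutually singular. Moreover $\theta(h)\to1$ as $h\downarrow h_c$.
\item For $h>h_s$ we have $\theta(h)=0$ and $\mu^{\ee,+}=\mu^{\ee,-}$. For $h$ large enough, $0\le\E\,\mu^\ee(\varphi_x\varphi_y)\leq Ce^{-c|x-y|}$.
\end{enumerate}
\end{theorem}

These two states account for all the phases of the model, except possibly at the countably many points where the convex function $\fq$ has a corner.

\begin{theorem}\label{thm:class}
The free energy is continuously differentiable on $(h_s,\infty)$. Let $h>h_c$ be any point at which it is differentiable.
\begin{enumerate}
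\item $\PP$-a.s., every tempered Gibbs measure lies stochastically between $\mu^{\ee,-}$ and $\mu^{\ee,+}$. In particular these two measures are extremal, and for $h>h_s$ there is exactly one tempered Gibbs measure.
\item Every covariant state equals $\alpha\mu^{\ee,+}+(1-\alpha)\mu^{\ee,-}$ for some constant $\alpha\in[0,1]$.
\end{enumerate}
\end{theorem}

Finally, the symmetry breaking is visible in finite boxes, where an arbitrarily small boundary height selects the side.

\begin{theorem}\label{thm:finite}
There is $h_1\in(h_c,h_s]$ such that for $h\in(h_c,h_1)\cup(h_s,\infty)$ the following holds $\PP$-a.s.
\begin{enumerate}
\item Under $\mu^{\ee,0}_{\Lambda_n}$, the variable $m_n$ converges in law to $\theta(h)$ times a fair random sign.
\item If $\fq$ is differentiable at $h$, then for every constant boundary condition $u>0$, $m_n\to\theta(h)$ in $\mu^{\ee,u}_{\Lambda_n}$-probability.
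\end{enumerate}
\end{theorem}

\begin{rem}
\begin{enumerate}
\item The symmetry breaking is due to the disorder. If $d\geq3$ and all $V_x$ are nonnegative, Lemma~\ref{lem:mono} below bounds $\mu^\ee(\varphi_x\varphi_y)$ by the Green function, so there is no long-range order. This applies to the whole localized phase of the homogeneous model. For $\pm1$ disorder and $d\geq3$ it gives $-\log\cosh b<h_s(b)\leq b$.
\item Three points remain open. We do not prove Theorem~\ref{thm:finite} on $[h_1,h_s]$, where we only have its infinite volume form, Theorem~\ref{thm:ssb}. We do not prove exponential decay for every $h>h_s$. We do not exclude corners of $\fq$ in $(h_c,h_s]$.
\end{enumerate}
\end{rem}

\subsection{Related results}

Coquille and Mi\l o\'s \cite{CM2} showed that $\fq$ can be positive although $h<0$, and \eqref{eq:hc} is the sharp form of this. The transition at $h_c$ is of second order for $d\geq3$ \cite{GL18,GL22} and of infinite order for $d=2$ \cite{Lac}.

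The closest earlier work is \cite{GL22}. For $d\geq3$, Giacomin and Lacoin prove there that as $h\downarrow h_c$, on all but a vanishing fraction of a large box, $|\varphi_x|$ is equivalent to $(2G_{\Z^d}(0,0)|\log(h-h_c)|)^{1/2}$. In \cite[Section 1.5.2]{GL22} they raise the question of the sign. They conjecture the two limits of Theorem~\ref{thm:finite} for all $h>h_c$, with an order parameter which tends to one at $h_c$ and vanishes above a threshold. Theorems~\ref{thm:ssb} and~\ref{thm:finite} establish this symmetry breaking, with the restrictions stated above, and show that it also takes place for $d=2$. To our knowledge, even tightness of $\varphi_0$ throughout the localized phase had not been proved. For homogeneous attractive pinning, tail estimates and decay of correlations are classical \cite{DV,IV,BV}, but the proofs need a potential of one sign. For the one-dimensional disordered model see \cite{GT}.

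We work with the random cluster representation of a real spin system with an even potential. This representation and the FKG inequality for $|\varphi|$ are known \cite{LW,LO}, and they underlie recent sharpness results for homogeneous models \cite{PV,GKPPS}. Our starting point is that the representation is monotone in the environment whatever the signs of the $V_x$. This has two consequences. A bound valid in typical environments becomes an averaged bound after a small increase of $h$ (Lemma~\ref{lem:sprinkle}), which gives localization. At $h=h_c$, erasing the disorder on any set of sites can only lower connection probabilities on average (Lemma~\ref{lem:anneal}). We keep it on a sparse grid and show that this already forces the field to one side of the well in a large box. The resulting finite size criterion persists slightly above $h_c$.

Several classical ideas are also used. Changes of measure on the environment are standard for pinning models \cite{GL18,Lac}. Conditioning on a grid comes from entropic repulsion \cite{BDZ}. The bound \eqref{eq:MM} is a discrete form of the Modica--Mortola inequality \cite{Mod}. The coarse graining follows \cite{DP,Pis}, and the use of differentiability to classify states follows \cite{Leb,Gri}.

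\subsection{Monotonicity}

From now on we omit $\ee$ from the notation, we omit $\eta$ when it is zero, and an index $n$ stands for $\Lambda_n$. Constants $c,C$ may depend on $d,a,b,h$ and $\PP$. The random walk estimates we use can be found in \cite{LL}.

Given $\varphi$, open each edge $xy$ meeting $\Lambda$ independently with probability $1-\exp(-(\varphi_x\varphi_y)^+/d)$. All other edges are closed. Let $\omega$ be the indicator of the open edges and $\rho=|\varphi|$. We write $\nu_\Lambda^\eta$ for the law of $(\rho,\omega)$, and $x\con y$ if an open path joins $x$ to $y$. Put
\[
J_{xy}=\frac{\rho_x\rho_y}{2d},\qquad w_x(s)=\exp\big(-s^2/2+V_x\ind{s\leq a}\big).
\]
For signs $s,s'$ we have $e^{Jss'}=e^{-J}(1+(e^{2J}-1)\ind{s=s'})$. Hence, for $\eta\geq0$, the density of $\nu^\eta_\Lambda$ is proportional to
\begin{equation}\label{eq:FK}
2^{k(\omega)}\prod_{x\in\Lambda}w_x(\rho_x)\prod_{xy}e^{-J_{xy}}\big(e^{2J_{xy}}-1\big)^{\omega_{xy}},
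\end{equation}
where $k(\omega)$ counts the clusters contained in $\Lambda$. In this case,
\begin{equation}\label{eq:insert}
\nu^\eta_\Lambda(\omega_{xy}=1\mid\rho\text{ and the other edges})\geq\tanh J_{xy}.
\end{equation}
For general $\eta$, the measure $\nu_\Lambda^\eta$ is $\nu_\Lambda^{|\eta|}$ conditioned on the decreasing event that no open path joins boundary sites where $\eta$ has opposite signs. In all cases the sign of $\varphi$ is constant on clusters and, given $(\rho,\omega)$, the clusters contained in $\Lambda$ carry independent fair signs.

\begin{lemma}\label{lem:mono}
For $\eta\geq0$, the measure $\nu^\eta_\Lambda$ is positively associated, stochastically increasing in $\eta$, and decreasing in each $V_x$. The measure $\nu_\Lambda$ is increasing in $\Lambda$. For every $\eta$ we have $\nu_\Lambda^\eta\preceq\nu_\Lambda^{|\eta|}$. Finally, the law $\mu_\Lambda^\eta$ of $\varphi$ is increasing in $\eta$.
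\end{lemma}

\begin{proof}
For $\eta\geq0$, the density of $\rho$ is proportional to $Z^+(J)\prod_xw_x(\rho_x)$, where $Z^+(J)$ is the Ising partition function with couplings $J$ and plus boundary condition. By the Griffiths inequalities, all first and second derivatives of $\log Z^+$ in $J$ are nonnegative. So its mixed second derivatives in the variables $\rho_x$, $x\in\Lambda\cup\partial\Lambda$, are nonnegative. By the FKG and Holley inequalities \cite{Pre}, $\rho$ is positively associated, and its conditional law in any subset increases with its values elsewhere. Comparison with the value zero gives monotonicity in $\Lambda$. Raising $V_x$ tilts the law by a decreasing function.

Given $\rho$, the law of $\omega$ is a wired random cluster measure with cluster weight $2$. It is positively associated and increasing in $J$ \cite{Gri}. The statements therefore extend from $\rho$ to $(\rho,\omega)$. Association gives $\nu_\Lambda^\eta\preceq\nu_\Lambda^{|\eta|}$. The last claim is Holley's inequality for $\varphi$, which holds for any single-site potential.
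\end{proof}

Let $A$ be an increasing event. As a function of one coordinate $v=V_x$,
\begin{equation}\label{eq:mobius}
\nu_\Lambda(A)=\frac{\alpha+\beta e^v}{\alpha'+\beta'e^v},\qquad\alpha,\beta\geq0,\quad\alpha',\beta'>0,
\end{equation}
and this function is nonincreasing by Lemma~\ref{lem:mono}. The next two lemmas rest on this observation.

\begin{lemma}\label{lem:anneal}
Let $h=h_c$ and $S\subset\Lambda$. Let $\nu_{\Lambda,S}$ be the measure with zero boundary condition in which $V_x$ is replaced by $0$ for $x\notin S$. Then $\E\nu_\Lambda(A)\geq\E\nu_{\Lambda,S}(A)$ for every increasing event $A$.
\end{lemma}

\begin{proof}
As a function of $\xi=e^v$, the ratio \eqref{eq:mobius} has the form $c_1+c_2/(\alpha'+\beta'\xi)$ with $c_2\geq0$, so it is convex. Since $\E e^{V_x}=1$, we may apply Jensen's inequality at each site outside $S$ in turn.
\end{proof}

\begin{lemma}\label{lem:sprinkle}
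For $\epsilon\in(0,1]$ there is $q\in(0,1]$, depending only on $\epsilon$, $b$ and $\PP$, such that for all $h$, all $\Lambda$ and all increasing events $A$ of positive probability,
\[
\E\,\nu_{\Lambda,h+\epsilon}(A)\leq\exp\big(q\,\E\log\nu_{\Lambda,h}(A)\big).
\]
Here the second index is the mean of the potential.
\end{lemma}

\begin{proof}
Let $X(V)=-\log\nu_\Lambda(A)\geq0$. It suffices to prove
\begin{equation}\label{eq:hyper}
-\tfrac1q\log\E e^{-qX(V+\epsilon)}\geq\E X(V).
\end{equation}

First fix all coordinates but one. By \eqref{eq:mobius}, $X'=s_1-s_2$, where $s_1=\beta'e^v/(\alpha'+\beta'e^v)$ and $s_2=\beta e^v/(\alpha+\beta e^v)$, and $X''=X'(1-s_1-s_2)$. Thus $0\leq X'\leq1$ and $|X''|\leq X'$. With $D=X'(h)\le1$ we get
\[
De^{-|v-h|}\leq X'(v)\leq De^{|v-h|}.
\]
Subtract a constant so that $X(h)=0$, and put $Y=X(V_x+\epsilon)$ and $U=b|e_x|+1$. Then $|Y|\leq\min(U,De^U)$ and $Y-X(V_x)\geq\epsilon De^{-U}$. Therefore
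\[
\E e^{-qY}\leq1-q\E Y+q^2\E\big(Y^2e^{|Y|}\big)\leq1-q\E X(V_x)-q\epsilon D\,\E e^{-U}+q^2D\,\E e^{3U}.
\]
This proves \eqref{eq:hyper} in one variable, with $q=\epsilon\,\E e^{-U}/\E e^{3U}$.

We add the variables one at a time, as for hypercontractive inequalities. For $B\subset\Lambda$, let $T_B$ be the operation on the left of \eqref{eq:hyper}, with shift and expectation applied only to the coordinates in $B$, and let $\E_B$ be the expectation over these coordinates. The map $T_B$ is monotone, and it is concave by H\"older's inequality. For $x\notin B$, the one-variable bound, Jensen's inequality and induction give
\[
T_{B\cup\{x\}}X=T_BT_{\{x\}}X\geq T_B\E_{\{x\}}X\geq\E_{\{x\}}T_BX\geq\E_{B\cup\{x\}}X.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:loc}}

\subsubsection{Case $h>h_c$}

By Lemma~\ref{lem:mono}, $\E\mu_\Lambda(\delta_0)$ decreases to a limit $\dd(h)$ as $\Lambda\uparrow\Z^d$, and $\dd$ is nondecreasing. If $\Lambda_k(x)\subset\Lambda_n$, then $\dd(h)\leq\E\mu_n(\delta_x)\leq\E\mu_k(\delta_0)$. Hence $\Av_{x\in\Lambda_n}\E\mu_n(\delta_x)\to\dd(h)$. The left side is the derivative of the mean finite volume free energy, so $\dd(h)$ is a subgradient of $\fq$ at $h$. By \eqref{eq:hc}, $\dd(h)>0$ for $h>h_c$.

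\begin{lemma}\label{lem:contacts}
For $h>h_c$ there is $c_0(h)>0$, with $c_0(h)\to\infty$ as $h\to\infty$, such that for all finite $B$ and $\Lambda$,
\[
\E\mu_\Lambda(\text{no contact in }B)\leq e^{-c_0(h)|B|}.
\]
\end{lemma}

\begin{proof}
Sites outside $\Lambda$ are contacts, so we may assume $B\subset\Lambda$. The event $A$ in question is increasing. We have
\[
-\partial_h\log\nu_\Lambda(A)=\sum_{x\in\Lambda}\big(\nu_\Lambda(\delta_x)-\nu_\Lambda(\delta_x\mid A)\big)\geq\sum_{x\in B}\nu_\Lambda(\delta_x),
\]
because every term of the first sum is nonnegative by association. Let $\epsilon=\min(1,(h-h_c)/3)$. Take expectations, integrate from $h_c+\epsilon$ to $h-\epsilon$, and apply Lemma~\ref{lem:sprinkle}. This gives the claim with $c_0(h)=q\,(h-h_c-2\epsilon)\,\dd(h_c+\epsilon)$.
\end{proof}

\emph{Tightness.} We shall use twice the crude bound
\begin{equation}\label{eq:crude}
\frac{d\mu_\Lambda^\eta}{dP_\Lambda^\eta}\leq\exp\sum_{x\in\Lambda}|V_x|.
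\end{equation}
Since $P_n(e^{\calH_n/2})=2^{|\Lambda_n|/2}$, Jensen's inequality and \eqref{eq:crude} give $\E\mu_n(\calH_n)\leq C|\Lambda_n|$. If $|\varphi_x|>t>a$ and $\Lambda_R(x)$ contains a contact, then some edge of $\Lambda_R(x)$ carries a gradient of size at least $(t-a)/(dR)$. By monotonicity in the volume, for every $\Lambda$,
\[
\E\mu_\Lambda(|\varphi_0|>t)\leq\liminf_{n\to\infty}\Av_{x\in\Lambda_n}\E\mu_n(|\varphi_x|>t)\leq e^{-c_0|\Lambda_R|}+\frac{CR^{d+2}}{(t-a)^2}.
\]
With $R=\lceil\log t\rceil$ the right side is at most $C/t$ for large $t$.

\emph{Convergence.} Realize the measures $\nu_n$ as an increasing sequence on one probability space. The limit $(\rho,\omega)$ satisfies $0<\rho_x<\infty$ for all $x$, almost surely for a.e.\ $\ee$. Its law $\nu$ does not depend on the exhausting sequence, so it commutes with the shifts. Two sites are connected in $\omega$ if and only if they are connected for all large $n$. Hence $\mu_\Lambda$ converges to the measure $\mu$ obtained from $\nu$ by giving independent fair signs to all clusters, finite or not. The kernels \eqref{eq:model} are continuous in $\eta$, so $\mu$ is a Gibbs measure. The rule for sampling $\omega$ from $\varphi$, positive association, \eqref{eq:insert} and Lemma~\ref{lem:contacts} all pass to the limit.

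\emph{Tails.} Let $M(R)=\max_{\Lambda_R}|\varphi|$. By the bound $C/t$ and the Borel--Cantelli lemma, $M(R)=O(R^{d+2})$ almost surely under $\E\mu$. Let $g_R=\log R$ for $d=2$ and $g_R=1$ for $d\geq3$, and let $s_R=C_1(g_RR^d)^{1/2}$ for $R\ge2$. Let $u$ be the harmonic function in $\Lambda_{2R-1}$ with boundary values $\varphi$. The free field in this box has variances at most $Cg_R$. By \eqref{eq:crude}, for $C_1$ large,
\[
\E\mu\Big(\max_{\Lambda_R}|\varphi-u|>s_R\Big)\leq\exp\big(CR^d-cs_R^2/g_R\big)\leq e^{-R^d}.
\]
Fix $\epsilon>0$. By Lemma~\ref{lem:contacts}, with probability at least $1-Ce^{-cR^d}$, every $x\in\Lambda_R$ is within distance $\epsilon R$ of a contact $y\in\Lambda_R$. The gradient estimate for harmonic functions gives $|u_x-u_y|\leq C_d\,\epsilon M(2R)$. For $\epsilon$ small we conclude that
\[
M(R)\leq a+2s_R+2^{-d-3}M(2R)
\]
with probability at least $1-Ce^{-cR^d}$. Apply this at all the scales $2^jR$, $j\geq0$. The remainder tends to zero by the growth bound on $M$, and we obtain
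\[
\E\mu\big(M(R)>Cs_R\big)\leq Ce^{-cR^d}.
\]
This is the stated tail for $\mu$. It holds for $\mu_\Lambda$ because $\nu_\Lambda\preceq\nu$, and it implies that $\mu$ is tempered.\qed

\subsubsection{Case $h\leq h_c$}

The probability $\mu_\Lambda(|\varphi_0|\leq t)$ decreases with $\Lambda$ and increases with $h$. So the claim follows from the first bound below. The second bound is the key to Theorem~\ref{thm:ssb}.

\begin{prop}\label{prop:key}
Let $h=h_c$. For all $\epsilon,t>0$ there is an integer $L\ge1$ such that
\[
\E\nu_{7L}(\rho_0\leq t)\leq\epsilon\qquad\text{and}\qquad\max_{z\in\Lambda_L}\E\nu_{7L}(0\ncon z)\leq\epsilon .
\]
\end{prop}

\begin{proof}
Let $r$ be an even integer, which will tend to infinity. Set
\[
\sigma^2=G_{\Lambda_{r/2-1}}(0,0),\qquad\kappa=r^{d-2}\sigma^2,\qquad N=\lceil\kappa^4\rceil,\qquad L=rN/2,\qquad\calE=\kappa N^{d-2}\log^2N .
\]
We have $\sigma^2=\frac2\pi\log r+O(1)$ for $d=2$, and $\sigma^2=G_{\Z^d}(0,0)-O(r^{2-d})$ for $d\geq3$. In both cases $1\leq\sigma^2\leq\kappa$ and $\kappa\to\infty$.

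We work in $\Lambda=\Lambda_{6L}$ with zero boundary condition, and write $P=P_\Lambda$ and $\calH=\calH_\Lambda$. We keep the potential only on the grid $S=r\Lambda_N\subset\Lambda_{2L}$. Let $Q$ be the joint law of $(\ee,\varphi)$ in this diluted model:
\[
Q=\frac1{Z(\ee)}\,Q^*,\qquad Q^*(d\ee,d\varphi)=e^{\sum_{x\in S}V_x\delta_x}\,\PP(d\ee)P(d\varphi),\qquad Z(\ee)=P\big(e^{\sum_{x\in S}V_x\delta_x}\big).
\]
Since $\E e^{V_x}=1$, the measure $Q^*$ is also a probability measure. Under $Q^*$ the field has law $P$. Given the field, the $e_x$ are independent, and their law is tilted by $e^{V_x}$ at the contacts in $S$.

For $x\in S$, let $A_x\varphi$ be the average of $\varphi$ over $\partial\Lambda_{r/2-1}(x)$ with respect to the harmonic measure seen from $x$. By the Markov property, under $P$ the variables $\varphi_x-A_x\varphi$, $x\in S$, are i.i.d.\ $\mathcal N(0,\sigma^2)$ and independent of $(A_x\varphi)_{x\in S}$. The Green function asymptotics give, for $x\in S$ and $y\in\Lambda$,
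\begin{equation}\label{eq:var}
\Var_P(A_x\varphi)=G_\Lambda(x,x)-\sigma^2\leq Cr^{2-d}\log N=\frac{C\sigma^2\log N}\kappa,\qquad\Var_P(\varphi_y)\leq C\sigma^2.
\end{equation}

Fix $T\geq1$. We say that an event is \emph{likely} if its $Q$-probability tends to one as $r\to\infty$. Only the constants written $C_T$ or $c_T$ depend on $T$.

\medskip\noindent\emph{Step 1: comparison of $Q$ and $Q^*$.} Let $t_0=C\sigma\sqrt{\log N}$ with $C$ large. Let $k$ equal $t_0$ on $\Lambda_{2L}$ and decrease linearly to zero at $\partial\Lambda$. Then
\[
\calH(k)\leq Ct_0^2L^{d-2}\leq C\calE/\log N .
\]
By \eqref{eq:var}, $\varphi+k>a$ on all of $S$ with $P$-probability at least $1/2$. The density of the law of $\varphi+k$ with respect to $P$ has $L^2$ norm $e^{\calH(k)}$. By the Cauchy--Schwarz inequality, for every $\ee$,
\[
Z(\ee)\geq P(\text{no contact in }S)\geq\tfrac14e^{-2\calH(k)}\geq e^{-C\calE/\log N}.
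\]
Thus \emph{any event which fails with $Q^*$-probability at most $e^{-c\calE}$ is likely.}

\medskip\noindent\emph{Step 2: few local averages are near the well.} Let $p(u)$ be the probability that a $\mathcal N(u,\sigma^2)$ variable lies in $[-a,a]$. Let $m=\E(e_0e^{V_0})$, which is positive because $e_0$ is centered and not constant. Under $Q^*$, given $(A_x\varphi)_{x\in S}$, the variables $e_x$, $x\in S$, are independent. They have means $m\,p(A_x\varphi)$ and uniformly bounded exponential moments. Let $\ell=(N^d\calE)^{1/2}=\sqrt\kappa\,N^{d-1}\log N$, so that $\ell=o(N^d)$. By Bernstein's inequality,
\[
Q^*\Big(\sum_{x\in S}e_x\leq m\sum_{x\in S}p(A_x\varphi)-\ell\Big)\leq e^{-c\ell^2/N^d}=e^{-c\calE}.
\]
Under $Q$, however, the environment has law $\PP$. So $\sum_{x\in S}e_x\leq\ell$ is likely, by Chebyshev's inequality. With Step 1, it is likely that $\sum_{x\in S}p(A_x\varphi)\leq2\ell/m$. Now $p(u)\geq c_T/\sigma$ for $|u|\leq(T+1)\sigma$, and $\sigma\sqrt\kappa\leq N^{1/4}$. Hence it is likely that
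\begin{equation}\label{eq:low}
\#\{x\in S:|A_x\varphi|\leq(T+1)\sigma\}\leq C_TN^{d-3/4}\log N .
\end{equation}

\medskip\noindent\emph{Step 3: the local averages vary slowly.} Let $\mathcal T$ be the set of fields $\psi$ such that
\[
\max_{x\in S}|A_x\psi|\leq\sigma\qquad\text{and}\qquad\Av_{y\in\Lambda_{2L}}\psi_y^2\leq C\sigma^2 .
\]
By \eqref{eq:var}, the first condition fails with $P$-probability at most $CN^de^{-c\kappa/\log N}\to0$. So $P(\mathcal T)\geq1/2$ if $C$ and $r$ are large. The squared Cameron--Martin norm of $P$ is $2\calH$. By the Gaussian isoperimetric inequality \cite{Bor}, outside an event of $P$-probability at most $e^{-\calE}$ we can write
\begin{equation}\label{eq:decomp}
\varphi=\psi+k,\qquad\psi\in\mathcal T,\qquad\calH(k)\leq\calE .
\end{equation}
By Step 1 this is likely. From now on we assume \eqref{eq:low} and \eqref{eq:decomp}, and argue deterministically.

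For $x\in S$, let $\bar k_x$ be the mean of $k$ on $\Lambda_{2r}(x)$, and let $I_x$ be the sum of its squared gradients in this cube. The Poincar\'e inequality gives $\sum_{\Lambda_{2r}(x)}(k-\bar k_x)^2\leq Cr^2I_x$. Let $F$ be a section of the cube by a coordinate hyperplane. Applying the Cauchy--Schwarz inequality on each line orthogonal to $F$, we get
\[
\sum_F(k-\bar k_x)^2\leq\frac Cr\sum_{\Lambda_{2r}(x)}(k-\bar k_x)^2+CrI_x\leq CrI_x .
\]
The harmonic measures defining the $A_x$ give mass at most $Cr^{1-d}$ to each point, by comparison with a half-space. Therefore $(A_{x'}k-\bar k_x)^2\leq Cr^{2-d}I_x$ whenever $x'\in S$ and $|x'-x|\leq r$.

Put $g_x=A_xk/\sigma$, and let $x(y)$ be a point of $S$ nearest to $y$. Since $\sum_xI_x\leq C\calE$, these bounds give
\begin{equation}\label{eq:energy}
\sum_{x\sim x'}(g_x-g_{x'})^2+r^{-d}\sum_{y\in\Lambda_{2L}}\Big(\frac{k_y}\sigma-g_{x(y)}\Big)^2\leq\frac{C\calE}\kappa=CN^{d-2}\log^2N=:D,
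\end{equation}
where $x\sim x'$ denotes neighbors in the grid $S$.

\medskip\noindent\emph{Step 4: there is no room for a change of sign.} Let $S_0=\{x\in S:|g_x|\leq T\}$. As $|A_x\psi|\leq\sigma$, its size is bounded by \eqref{eq:low}. Let $\hat g$ be $g$ truncated to $[-1,1]$. If $x,x'\notin S_0$, then $|\hat g_x-\hat g_{x'}|$ is $0$ or $2$, so it is at most $(g_x-g_{x'})^2$. On the other edges we use the Cauchy--Schwarz inequality. This gives
\begin{equation}\label{eq:MM}
\sum_{x\sim x'}|\hat g_x-\hat g_{x'}|\leq(2d|S_0|D)^{1/2}+D=o(N^{d-1}).
\end{equation}
By the $\ell^1$ Poincar\'e inequality in the cube $S$,
\[
\sum_{x,x'\in S}|\hat g_x-\hat g_{x'}|\leq CN^{d+1}\sum_{x\sim x'}|\hat g_x-\hat g_{x'}|=o(N^{2d}).
\]
Since $\hat g=\pm1$ outside $S_0$, there is a sign $s$ such that $sg_x>T$ for all but $o(N^d)$ points of $S$. By \eqref{eq:energy}, $|k_y/\sigma-g_{x(y)}|\leq T/4$ outside a fraction $o(1)$ of $\Lambda_{2L}$. By the definition of $\mathcal T$, $|\psi_y|\leq T\sigma/4$ outside a fraction $C/T^2$. So the following event is likely: for some sign $s$, we have $s\varphi_y\geq T/2$ outside a fraction $C/T^2$ of $\Lambda_{2L}$.

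\medskip\noindent\emph{Conclusion.} Take $T>2t$. Two sites in different clusters have opposite signs with conditional probability $1/2$. So for $r$ large and every $z\in\Lambda_L$,
\[
\Av_{y\in\Lambda_L}\E\nu_{\Lambda,S}(\rho_y\leq t)\leq\frac C{T^2},\qquad
\Av_{y\in\Lambda_L}\E\nu_{\Lambda,S}(y\ncon y+z)=2\Av_{y\in\Lambda_L}Q(\varphi_y\varphi_{y+z}<0)\leq\frac C{T^2}.
\]
The events $\{\rho_y\le t\}$ and $\{y\ncon y+z\}$ are decreasing. By Lemma~\ref{lem:anneal} the two bounds hold for $\nu_\Lambda$. Since $\Lambda\subset\Lambda_{7L}(y)$, they hold for $\nu_{\Lambda_{7L}(y)}$ as well. It remains to translate $y$ to the origin and to choose $T$ large.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ssb}}

\subsubsection{The two states}

Let $h>h_c$. We write $\E\nu$ also for the joint law of $(\ee,\rho,\omega)$. It is shift invariant, and we claim that it is mixing. Let $f,g\geq0$ be bounded, continuous, decreasing local functions of $(\rho,\omega)$. For $k$ large and $|x|>2k+1$, Lemma~\ref{lem:mono} gives
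\[
\nu(f)\,\nu(g\circ\tau_x)\leq\nu(f\cdot g\circ\tau_x)\leq\nu_{\Lambda_k}(f)\,\nu_{\Lambda_k(x)}(g\circ\tau_x).
\]
Multiply by $u(\ee)v(\tau_x\ee)$, with $u,v\geq0$ bounded, and take expectations. Let $|x|\to\infty$, using that $\PP$ is mixing, and then $k\to\infty$. Both bounds tend to $\E\nu(uf)\,\E\nu(vg)$. The products $uf$ span a dense subspace of $L^2(\E\nu)$, so the claim follows.

By \eqref{eq:insert}, each edge is open with positive conditional probability given the others. A shift invariant percolation on $\Z^d$ with this property has at most one infinite cluster \cite{BK,GKN}. Define
\[
\theta(h)=\E\nu(0\con\infty),\qquad h_s=\sup\{h>h_c:\theta(h)>0\}.
\]
The function $\theta$ is nonincreasing by Lemma~\ref{lem:mono}. It is less than one because the origin is isolated with positive probability. Let $\mu^\pm$ be obtained from $\nu$ by giving the sign $\pm$ to the infinite cluster and independent fair signs to the finite ones. Then $\mu=\frac12(\mu^++\mu^-)$, and $\mu^+=\mu^-$ if $\theta=0$.

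Under $\E\mu^\pm$, the variable $m_n$ converges almost surely by the ergodic theorem. The infinite cluster has density $\theta$. The contribution of the finite clusters to $m_n$ has second moment $\Av_{x,y\in\Lambda_n}\E\nu(x\con y,\,x\ncon\infty)\to0$. So the limit is $\pm\theta$. If $\theta>0$, then $\mu^\pm$ is $\mu$ conditioned on the tail event $\{\lim m_n=\pm\theta\}$, and is therefore a tempered Gibbs measure.

\subsubsection{Case $h$ close to $h_c$}\label{sec:peierls}

Fix a small $\epsilon>0$. By Proposition~\ref{prop:key} and continuity in $h$ in a finite volume, there are $L$ and $h(\epsilon)>h_c$ such that for $h\leq h(\epsilon)$,
\[
\E\,\zeta\leq\epsilon,\qquad\text{where}\quad\zeta(\ee)=\sum_z\nu_{7L}(0\ncon z)
\]
and $z$ runs over the neighbors of $0$ in the lattice $L\Z^d$.

Call an edge of $L\Z^d$ \emph{good} if its endpoints are connected in $\omega$, and \emph{bad} otherwise. Given a set $\gamma$ of $m$ such edges, choose at least $c_dm$ of their endpoints at mutual distances greater than $15L$. Let $W_\gamma$ be the product of $\zeta(\tau_v\ee)$ over the chosen points $v$. The measure with zero boundary condition on the union of the boxes $\Lambda_{7L}(v)$ is a product measure, and the environments in these boxes are independent. So if $\Lambda$ contains the boxes and $\eta\geq0$, Lemma~\ref{lem:mono} gives
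\begin{equation}\label{eq:peierls}
\nu^\eta_\Lambda(\text{all edges of }\gamma\text{ are bad})\leq W_\gamma,\qquad\E W_\gamma\leq\epsilon^{c_dm}.
\end{equation}
The same bound holds for $\nu$.

Say that two edges of $L\Z^d$ are adjacent if they lie on a common elementary square. A \emph{contour} is a finite set of edges which is connected for this relation. At most $C_d^m$ contours of size $m$ contain a given edge. We use the following standard fact \cite{DP,Tim}: if $L\Z^d$, or a cube in it, is split into two connected sets, one of which is finite, then the edges between them form a contour.

If $0\ncon\infty$, the component of $0$ formed by good edges is finite. It is then surrounded by a contour of bad edges, of some size $m$, which lies within distance $CmL$ of the origin. Hence, for $h_c<h\leq h(\epsilon)$,
\[
1-\theta(h)\leq\sum_{m\geq1}Cm^d\,C_d^m\epsilon^{c_dm},
\]
where all constants depend only on $d$. The right side tends to zero with $\epsilon$. Thus $\theta(h)\to1$ as $h\downarrow h_c$, and $h_s>h_c$.

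For later use, fix $\epsilon$ so small that this sum is less than $1$ and $C_d\epsilon^{c_d}\leq1/2$, and put $h_1=h(\epsilon)$.

\subsubsection{Case $h$ large}

Let $\hat\mu^\eta$ be the free field in $\Lambda_{2R}$ with boundary condition $|\eta|\leq a$, conditioned to stay in $[-a,a]$. Let $\hat\nu^\eta$ be the corresponding law of $(\rho,\omega)$. These are the limits of our measures as all $V_x\to+\infty$, so Lemma~\ref{lem:mono} applies to them.

We use Dobrushin's argument. Given the other heights, $\varphi_x$ is a $\mathcal N(s,1)$ variable conditioned on $[-a,a]$, where $s\in[-a,a]$ is the average of its neighbors. The derivative of its mean with respect to $s$ is its variance. This variance is less than $1$ by integration by parts, hence at most some $\lambda<1$ by compactness. A monotone coupling of $\hat\mu^a$ and $\hat\mu^{-a}$, together with symmetry, now gives
\[
0\le\hat\mu^a(\varphi_x)\leq\lambda\Av_{y\sim x}\hat\mu^a(\varphi_y).
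\]
So $\hat\mu^a(\varphi_x)\leq a\lambda^R$ for $x\in\Lambda_R$. On the other hand, by association,
\[
\hat\mu^a(\varphi_x)=\hat\nu^a\big(\rho_x\ind{x\con\Lambda_{2R}^c}\big)\geq\hat\nu^a(\rho_x)\,\hat\nu^a(x\con\Lambda_{2R}^c)\geq c\,\hat\nu^a(x\con\Lambda_{2R}^c).
\]
Hence, for all $|\eta|\leq a$ and with a constant that does not depend on $h$,
\begin{equation}\label{eq:confined}
\hat\nu^\eta(\Lambda_R\con\Lambda_{2R}^c)\leq CR^d\lambda^R=:\epsilon_R .
\end{equation}

Return to the measure $\E\mu$. Call $z\in R\Z^d$ \emph{defective} if some site of $\Lambda_{2R+1}(z)$ is not a contact. Call it \emph{crossed} if it is not defective and $\Lambda_R(z)\con\Lambda_{2R}(z)^c$. Consider $j$ points whose boxes $\Lambda_{2R+1}(z)$ are disjoint. By Lemma~\ref{lem:contacts}, they are all defective with probability at most $(|\Lambda_{2R+1}|e^{-c_0(h)})^j$. By the Markov property and \eqref{eq:confined}, they are all crossed with probability at most $\epsilon_R^j$.

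Let $n\ge10R$. If $0\con\Lambda_n^c$, there is a self-avoiding path from $0$ in $R\Z^d$, with diagonal steps allowed, made of $m=\lfloor n/(2R)\rfloor$ points which are defective or crossed. There are at most $3^{dm}$ paths, and $2^m$ ways to assign the two types. For each choice, at least $c_dm$ points of one type have disjoint boxes. Taking first $R$ and then $h$ large, we obtain
\[
\E\nu(0\con\Lambda_n^c)\leq Ce^{-cn}.
\]
In particular $h_s<\infty$. Since $\mu(\varphi_x\varphi_y)=\nu(\rho_x\rho_y\ind{x\con y})$, the decay of the covariance follows from the Cauchy--Schwarz inequality and Theorem~\ref{thm:loc}.\qed

\subsection{Proof of Theorem \ref{thm:class}}

\subsubsection{Differentiability above $h_s$}

Let $k<n$. Under $\nu_n$, let $D$ be the set of sites of $\Lambda_k$ which are not connected to $\Lambda_k^c$. Condition on $D$ and on $(\rho,\omega)$ outside $D$. The edges leaving $D$ are closed. By \eqref{eq:FK}, the conditional law in $D$ is $\nu_D$ tilted by the product of $e^{-J_{xy}}$ over these edges, which is a decreasing function. This law is therefore dominated by $\nu_D$, hence by $\nu_k$. It follows that
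\[
\nu_n(\delta_0)\geq\nu_k(\delta_0)-\nu_n(0\con\Lambda_k^c).
\]
For $h\geq h'>h_s$ we get
\[
0\leq\E\mu_k(\delta_0)-\dd(h)\leq\E\nu_{h'}(0\con\Lambda_k^c),
\]
where $\nu_{h'}$ is the infinite volume measure at $h'$. The right side tends to zero as $k\to\infty$. So on $[h',\infty)$ the subgradient $\dd$ is a uniform limit of continuous functions, and $\fq$ is $C^1$ on $(h_s,\infty)$.

\subsubsection{Influence of the boundary condition}

\begin{lemma}\label{lem:bc}
Let $h>h_c$. For a.e.\ $\ee$ the following holds. Suppose either that $\eta_n\equiv0$, or that $\fq$ is differentiable at $h$ and $\max_{\partial\Lambda_n}|\eta_n|=o(n)$. Then for every bounded Lipschitz local function $f$ of $(\rho,\omega)$,
\[
\Av_{x\in\Lambda_n}\big|\nu_n^{\eta_n}(f\circ\tau_x)-\nu(f\circ\tau_x)\big|\to0 .
\]
\end{lemma}

\begin{proof}
Let $x$ be uniform in $\Lambda_n$. We say that two coupled configurations \emph{agree locally} if their difference on any fixed neighborhood of $x$ tends to zero in probability.

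\medskip\noindent\emph{Step 1: zero boundary condition.} By the ergodic theorem, $V_x$ is tight, and under $\nu$ the variable $\rho_x$ is tight in $(0,\infty)$. We have $\nu_{\Lambda_k(x)}\preceq\nu_n\preceq\nu$ when $\Lambda_k(x)\subset\Lambda_n$. Apply this to $\arctan\rho_x$ and to $\omega_{xy}$, use the ergodic theorem, and let $k\to\infty$. It follows that $\nu_n$ and $\nu$ agree locally in a monotone coupling.

From now on assume that $\fq$ is differentiable at $h$, and that $|\eta_n|\leq M_n$ on $\partial\Lambda_n$, where $0<M_n=o(n)$.

\medskip\noindent\emph{Step 2: the contact fraction.} Let $u$ be the harmonic extension of $\eta_n$ to $\Lambda_n$, and fix a small $\gamma>0$. Let $\chi$ be a cutoff with gradient at most $C/(\gamma n)$, equal to $1$ on $\Lambda_{(1-2\gamma)n}$ and to $0$ outside $\Lambda_{(1-\gamma)n}$. By the gradient estimate for harmonic functions, $k=\chi u$ satisfies
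\[
\calH_n(k)\leq CM_n^2n^{d-2}/\gamma^2=o(n^d).
\]
Let $W=\sum_{y\in\Lambda_n}V_y\delta_y$. The measure $P_n^{\eta_n}$ is $P_n$ shifted by $u$. Replacing $u$ by $k$ changes only the terms of $W$ outside $\Lambda_{(1-2\gamma)n}$. The densities of the shifts by $\pm k$ have $L^{1+1/\gamma}$ norm $e^{\calH_n(k)/\gamma}$. H\"older's inequality and the bound $|W|\leq\sum|V_y|$ therefore give
\[
\big|\log P_n^{\eta_n}(e^W)-\log P_n(e^W)\big|\leq\sum_{\Lambda_n\setminus\Lambda_{(1-2\gamma)n}}|V_y|+2\gamma\sum_{\Lambda_n}|V_y|+\frac{\calH_n(k)}\gamma .
\]
Let $n\to\infty$ and then $\gamma\to0$. The free energy with boundary conditions $\eta_n$ converges to $\fq$, at every value of the parameter. By convexity,
\begin{equation}\label{eq:fraction}
\Av_{x\in\Lambda_n}\nu_n^{\eta_n}(\delta_x)\to(\fq)'(h).
\end{equation}
This applies in particular to the constant boundary conditions $0$ and $M_n$.

\medskip\noindent\emph{Step 3: the contact fraction determines the local law.} Condition on $\rho$ away from $x$ and on the edges not containing $x$. These edges divide the neighbors of $x$ into blocks by connectivity, with $\Lambda_n^c$ counted as a single vertex. The relative signs of $\varphi$ within each block are determined. Let $\pi$ denote the partition together with these relative signs, and let $\mathbf r=(\rho_y)_{y\sim x}$. Summing over the edges at $x$ and over the signs, we find that $\rho_x$ has conditional density proportional to
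\[
w_x(s)\prod_{B\in\pi}\cosh(s\,r_B),\qquad r_B=\frac1{2d}\Big|\sum_{y\in B}\varphi_y\Big| .
\]
So the conditional probability of a contact at $x$ is a continuous function $\Psi(V_x,\mathbf r,\pi)$. In the same way, the conditional probability that a given edge at $x$ is open is a continuous function of $(V_x,\mathbf r,\pi)$. Neither function depends on the boundary condition.

Suppose that $\mathbf r\leq\mathbf r'$, that $\mathbf r'$ has positive coordinates, and that $\pi'$ is at least as coarse as $\pi$ and has equal signs within each block. We claim that
\begin{equation}\label{eq:strict}
\Psi(v,\mathbf r',\pi')<\Psi(v,\mathbf r,\pi)\quad\text{unless }(\mathbf r,\pi)=(\mathbf r',\pi').
\end{equation}
Indeed, the logarithmic derivative in $s$ of the product of hyperbolic cosines is $\sum_Br_B\tanh(s\,r_B)$. For $s>0$, the function $r\mapsto r\tanh(sr)$ is strictly increasing, and strictly superadditive on $(0,\infty)$. So the ratio of the primed density to the unprimed one is strictly increasing in $s$, which proves \eqref{eq:strict}.

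Couple $(\rho,\omega)\sim\nu_n^{\eta_n}$ below $(\rho',\omega')\sim\nu_n^{M_n}$, using Lemma~\ref{lem:mono}. The data at $x$ are then ordered as above. By \eqref{eq:fraction}, the nonnegative variable
\[
\Psi(V_x,\mathbf r,\pi)-\Psi(V_x,\mathbf r',\pi')
\]
tends to zero in mean.

First take $\eta_n=0$. By Step 1, $\mathbf r$ is tight in $(0,\infty)^{2d}$. Replacing $\mathbf r'$ by $\min(\mathbf r',\mathbf r+1)$ only lowers the difference above, and leaves it nonnegative. By \eqref{eq:strict} and compactness,
\begin{equation}\label{eq:agree}
\mathbf r'-\mathbf r\to0\text{ in probability},\qquad\pi=\pi'\text{ with probability tending to one}.
\end{equation}
In particular $\mathbf r'$ is tight in $(0,\infty)^{2d}$. For general $\eta_n$ we have $0\leq\mathbf r\leq\mathbf r'$, so compactness again gives \eqref{eq:agree}. It follows that $\omega'_{xy}-\omega_{xy}\geq0$ tends to zero in mean. Thus both $\nu_n^{\eta_n}$ and $\nu_n$ agree locally with $\nu_n^{M_n}$. Together with Step 1, this proves the lemma.
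\end{proof}

\subsubsection{Tempered Gibbs measures}

Let $f$ be a bounded, Lipschitz, increasing function of the heights in $\Lambda_k$. Let $f_k(\rho,\omega)$ be its mean when the clusters reaching $\Lambda_k^c$ are given the sign $+$ and the others independent fair signs. This is a bounded Lipschitz local function. We have $\mu^M_\Lambda(f)\leq\nu_\Lambda^M(f_k)$ for $\Lambda\supset\Lambda_k$, and $\nu(f_k)\to\mu^+(f)$ as $k\to\infty$. Put
\[
\Delta_n(M)=\Av_{x\in\Lambda_n}\big|\nu^M_{\Lambda_n(x)}(f_k)-\nu(f_k)\big| .
\]

Let $\tilde\mu$ be a tempered Gibbs measure and $\gamma>0$. With $\tilde\mu$-probability tending to one, $\varphi\leq\gamma n$ on $\Lambda_{2n+1}$. Condition on the heights outside $\Lambda_n(x)$, use monotonicity in the boundary condition, and average over $x\in\Lambda_n$. This gives
\[
\tilde\mu(f)\leq\nu(f_k)+\liminf_{n\to\infty}\Delta_n(\gamma n).
\]
By stationarity and Lemma~\ref{lem:bc}, $\E\Delta_n(M_n)\to0$ whenever $M_n=o(n)$. A diagonal argument then shows that $\liminf_n\E\Delta_n(n/j)\to0$ as $j\to\infty$. By Fatou's lemma, $\inf_j\liminf_n\Delta_n(n/j)=0$ outside a $\PP$-null set, which does not depend on $\tilde\mu$. Letting $k\to\infty$, we get $\tilde\mu(f)\leq\mu^+(f)$.

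Countably many functions $f$ determine the stochastic order. So $\tilde\mu\preceq\mu^+$, and $\mu^-\preceq\tilde\mu$ by symmetry. If $\mu^+$ is a proper mixture of two Gibbs measures, both are tempered and dominated by $\mu^+$, so both equal $\mu^+$. This proves the first part.

\subsubsection{Covariant states}

Let $\tilde\mu$ be a covariant state, and sample $\omega$ from $\varphi$ as before. Choose $M_n=o(n)$ such that $|\varphi|\leq M_n$ on $\partial\Lambda_n$ with $\E\tilde\mu$-probability tending to one. Lemma~\ref{lem:bc} holds for every sequence $\eta_n$, hence uniformly over $|\eta|\leq M_n$. For $f$ as in that lemma, covariance and the Gibbs property give
\[
\E|\tilde\mu(f)-\nu(f)|=\E\Av_{x\in\Lambda_n}|\tilde\mu(f\circ\tau_x)-\nu(f\circ\tau_x)|\to0 .
\]
So $(\rho,\omega)$ has law $\nu$ under $\tilde\mu$. Let $s$ be the sign of the infinite cluster, if there is one. By the Gibbs property, given $(\rho,\omega,s)$, the finite clusters have independent fair signs. The conditional probability of $s=+$ given $(\ee,\rho,\omega)$ is shift invariant. By ergodicity of $\E\nu$ it is a constant $\alpha$, and $\tilde\mu=\alpha\mu^++(1-\alpha)\mu^-$.\qed

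\subsection{Proof of Theorem \ref{thm:finite}}

We treat $u=0$ and $u>0$ together, assuming in the second case that $\fq$ is differentiable at $h$. Probabilities refer to $\nu_n^u$ in a fixed typical environment.

If $A$ is a local event of $\omega$, then the density in $\Lambda_n$ of the sites at which $A$ occurs converges in probability to $\E\nu(A)$. To see this, apply Lemma~\ref{lem:bc} and the ergodic theorem to
\[
f=\Big|\Av_{y\in\Lambda_R}\mathbf 1_A\circ\tau_y-\E\nu(A)\Big|,
\]
whose mean under $\E\nu$ tends to zero as $R\to\infty$.

Call $x$ \emph{$K$-large} if $x\con\Lambda_K(x)^c$. The density of $K$-large sites thus tends to $\theta$ as $n\to\infty$ and then $K\to\infty$. The other sites contribute $o(1)$ to $m_n$, since away from the boundary their clusters have bounded size and independent fair signs. This proves the theorem for $h>h_s$. From now on $h_c<h<h_1$, and we use the notation of Section~\ref{sec:peierls}.

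\subsubsection{The giant cluster}

Let $\Gamma_n=L\Z^d\cap\Lambda_{n-7L}$. Let $\mathcal G_n$ be the event that $\Gamma_n$ contains no contour of bad edges of size at least $\log^2n$. By \eqref{eq:peierls}, $\sum_n\E\nu_n(\mathcal G_n^c)<\infty$. So $\nu_n^u(\mathcal G_n)\geq\nu_n(\mathcal G_n)\to1$ for a.e.\ $\ee$.

On $\mathcal G_n$, planar duality in a two-dimensional section gives a component $\calK$ of good edges which crosses $\Gamma_n$. It lies in a single cluster $\calC$ of $\omega$. Call the components of $\Gamma_n\setminus\calK$ \emph{holes}. The edges of $\Gamma_n$ leaving a hole form a contour of bad edges, of some size $m<\log^2n$. This contour lies in a cube of side $CmL$, whose complement in $\Gamma_n$ is connected and meets $\calK$. So the hole lies in that cube too.

Let $k\ge L$, let $x\in\Lambda_{n-k-7L}$, and let $v$ be a nearest point of $L\Z^d$. If $\Lambda_k(x)$ misses $\calK$, then $\Lambda_k(x)\cap\Gamma_n$ lies in a hole. By \eqref{eq:peierls},
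\[
\nu_n^u\big(\mathcal G_n,\ \Lambda_k(x)\cap\calK=\varnothing\big)\leq U_k(\tau_v\ee),\qquad U_k=\sum_\gamma W_\gamma .
\]
The sum runs over the contours $\gamma$ with $|\gamma|\geq ck/L$ which lie within distance $C|\gamma|L$ of the origin. We have $\E U_k\to0$ as $k\to\infty$. By the ergodic theorem, the density of the sites $x$ for which $\Lambda_k(x)$ misses $\calK$ tends to zero in probability, as $n\to\infty$ and then $k\to\infty$.

Suppose that $x$ is $K$-large with $K>k$, that $\Lambda_k(x)$ meets $\calK$, and that $x\notin\calC$. Then the restriction of $\omega$ to $\Lambda_{K+1}(x)$ has two clusters joining $\Lambda_k(x)$ to $\Lambda_K(x)^c$. This is a local event. By uniqueness of the infinite cluster, its $\E\nu$-probability tends to zero as $K\to\infty$.

Let $n$, then $K$, then $k$ tend to infinity. We find that $\calC$ contains all $K$-large sites except for a set of vanishing density. All sites of $\calC$ are $K$-large, so $|\calC|/|\Lambda_n|\to\theta$ and
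\[
m_n-\theta\,\sgn\varphi|_\calC\to0\quad\text{in probability}.
\]
For $u=0$ the sign of $\calC$ is fair. This proves the first part.

\subsubsection{Case $u>0$}

It remains to show that $\calC$ reaches $\Lambda_n^c$ with probability tending to one. Take a line of points of $\Gamma_n$ along one of its faces. Join each of them to $\Lambda_n^c$ by the straight segment orthogonal to that face. These segments are disjoint and have at most $9L$ edges. Holes have diameter $O(\log^2n)$, so on $\mathcal G_n$ the cluster $\calC$ meets at least $cn/\log^2n$ segments.

Let $\alpha=1/(40L)$, and call a segment \emph{strong} if $\rho\geq n^{-\alpha}$ on it. By Lemma~\ref{lem:mono},
\[
\nu_n^u(\rho_x\leq s)\leq\nu_{\{x\}}(\rho_x\leq s)\leq Cs,
\]
uniformly in the environment. So the expected number of segments which are not strong is $O(n^{1-\alpha})$. With probability tending to one, $\calC$ therefore meets at least $n^{3/4}$ strong segments.

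Condition on $\rho$ and explore the cluster of a given site edge by edge. Whenever the exploration reaches a strong segment for the first time, reveal all the edges of that segment. None of them has been revealed before. By \eqref{eq:insert}, for $n$ large they are all open with conditional probability at least $(cn^{-2\alpha})^{9L}\geq n^{-1/2}$. Hence the probability that some cluster meets $n^{3/4}$ strong segments without reaching $\Lambda_n^c$ is at most
\[
|\Lambda_n|\big(1-n^{-1/2}\big)^{n^{3/4}}\to0 .
\]
Thus $\calC$ has the sign of $u$ with probability tending to one, and $m_n\to\theta$.\qed

\end{document}
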